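\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Instability of the origin for superlinear systems]{Instability of the origin for superlinear systems with a periodic weight: a complex-analytic approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The origin of the scalar equation $u''+a(t)u^{2n+1}=0$ is stable whenever the periodic weight $a$ has positive mean. We show that this criterion fails completely for the system
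\[
u''+a(t)\nabla W(u)=0,\qquad u\in\R^{2}.
\]
For one explicit positive polynomial $W$ and every non-negative weight $a\not\equiv0$, the origin is Lyapunov stable if and only if $a$ is constant. For a sign-changing weight $a^{+}-\mu a^{-}$, the origin is unstable for all but countably many $\mu$. A positive definite formal first integral exists as soon as the mean is positive, so the instability is an Arnold diffusion beyond all orders. The proof reduces it to a nonlinear version of Borg's theorem.
\end{abstract}

\maketitle

\section{Introduction}\label{section-1}

This paper concerns the Lyapunov stability of the trivial solution of
\begin{equation}\label{syst}
u''+a(t)\nabla W(u)=0, \tag{$\mathcal{S}$}
\end{equation}
where $a\colon\R\to\R$ is a $T$-periodic weight with mean value $\bar a$ and $W$ is a positive superquadratic potential.

The question comes from the scalar equation $u''+a(t)g(u)=0$. Butler \cite{Bu} asked whether, for $g$ a superlinear power, a sign-changing weight with $\bar a<0$ always produces a positive periodic solution. Feltrin and Zanolin \cite{FeZa} proved that it does, and Feltrin, Sampedro and Zanolin \cite{FeSaZa} extended the result to planar systems. As pointed out in \cite{FeSaZa}, the same condition appears in Liu's study of the stability of the origin \cite{Li99,Li06}. For $g(u)=u^{2n+1}$, $n\ge1$, the origin is unstable if $\bar a<0$ and stable if $\bar a>0$. In other words, near the origin the weight can be replaced by its mean. It is natural to ask whether this remains true for systems.

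No finite order of perturbation theory can disprove it. When $\bar a>0$ the averaged energy has a strict minimum at the origin and, for the potential considered below, it can be corrected to a formal first integral. The origin is thus \emph{formally stable} (cf.~\cite{Gl,Mo58}), and a solution can leave it only by a slow drift of the kind discovered by Arnold \cite{Ar}.

Unstable elliptic equilibria are known in the smooth category \cite{Do,KMV}. In the analytic category the first non-resonant examples are due to Fayad \cite{Fa}, who adds infinitely many nearly resonant terms to an indefinite quadratic part; see \cite{FPSS} for a density result. Closer to our geometry are the theorems of Gelfreich and Turaev \cite{GeTu} and of Clarke and Turaev \cite{ClTu}, where drift along a normally hyperbolic cylinder is obtained for generic analytic maps and billiards. Examples and generic results do not decide the stability of a given system. In \eqref{syst} the drift is exponentially small, and the methods for detecting such effects \cite{Ba,Ge,La} require some Stokes constant to be nonzero. This is usually checked for small or generic perturbations, or numerically.

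Our aim is a complete answer, for a fixed potential, in the class of all non-negative weights. We take
\begin{equation}\label{def-W}
W(x,y)=\tfrac12\bigl(x^{16}-x^{12}y^{2}+y^{8}\bigr).
\end{equation}
The proof goes through the following steps.
\begin{enumerate}[leftmargin=70pt,labelsep=8pt]
\item[\textit{First step.}] Construct solutions which leave the invariant plane $y=y'=0$ and return to it after one short pulse of $y$.
\item[\textit{Second step.}] Show that, if the origin is stable, then at some arbitrarily low energy levels a whole family of pulses conserves the energy almost exactly.
\item[\textit{Third step.}] Continue this family to a complex singularity of the pulse, and deduce that the weight is \emph{reflectionless} for a scalar limit equation.
\item[\textit{Fourth step.}] Prove that a non-negative reflectionless weight is constant.
\end{enumerate}

The second step uses the scattering map of \cite{DLS} and a barrier argument in the spirit of \cite{GeTu,GLS,Moe}. The passage to a limit equation at a complex singularity is Lazutkin's idea \cite{La}; here a properness argument and the two-constants theorem replace the usual asymptotic matching. The fourth step is modelled on Borg's theorem for Hill's equation \cite{Bo}. Like Ushiki's theorem on entire maps \cite{Us}, it ends with an application of Liouville's theorem.

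These steps lead to the following result.

\begin{theorem}\label{th-intro}
Let $W$ be given by \eqref{def-W} and let $a$ be a locally integrable $T$-periodic function.
\begin{itemize}
\item[(i)] If $a\ge0$ and $a\not\equiv0$, the origin of \eqref{syst} is Lyapunov stable if and only if $a$ is constant almost everywhere.
\item[(ii)] If $a$ changes sign, the origin of \eqref{syst} with the weight $a^{+}-\mu a^{-}$ is unstable for every $\mu\ge0$ outside an at most countable set. This set can accumulate only at $\mu^{\#}:=\int_0^Ta^{+}/\int_0^Ta^{-}$.
\end{itemize}
\end{theorem}

In (i) the weight need not be smooth, generic, or close to a constant. For instance, $a(t)=2+\cos t$ gives an explicit analytic Hamiltonian system whose equilibrium is formally stable and Lyapunov unstable. We do not know of an earlier example of this kind. Notice also that both coordinate axes are invariant, and that on each of them the origin is stable when $\bar a>0$.

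The precise criterion is stated in Section~\ref{section-2}. Section~\ref{section-3} derives it from three properties, which are verified in Section~\ref{section-4}. Section~\ref{section-5} contains examples. The limit equation is studied in Appendix~\ref{appendix-A}, which can be read independently.

\section{Hypotheses and statement of the main results}\label{section-2}

\noindent\textbf{The potential $W$.}
From now on $W$ is the polynomial \eqref{def-W}. By Young's inequality,
\[
W(x,y)\ge\tfrac18(x^{16}+y^{8}),\qquad \nabla W(u)\cdot u\ge4W(u),
\]
so $W$ is positive definite and superquadratic. We write $E=\frac12|u'|^{2}+\bar aW(u)$.

\medskip
\noindent\textbf{Hypotheses on $a$.}
The weight is locally integrable and $T$-periodic, and solutions are meant in the Carath\'eodory sense. If $\bar a>0$, a linear change of time reduces \eqref{syst} to the case $\bar a=1$. To a weight of mean one we associate the \emph{limit equation}
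\begin{equation}\label{eq-Z}
ZZ''=\tfrac43\bigl((Z')^{2}-a(t)\bigr),
\end{equation}
for a non-vanishing complex function $Z$ of the real variable $t$. Equivalently, $v=Z^{-1/3}$ solves
\begin{equation}\label{eq-v}
v''=\tfrac49\,a(t)v^{7}.
\end{equation}

\begin{lemma}\label{lem-local}
There is an absolute constant $\sigma_0\in\mathopen]0,\frac12\mathclose[$ with the following property. Let $a$ be a real or complex $T$-periodic weight of mean one. There exist $R_0$ and $C$, depending only on a bound for $\|a-1\|_{L^1(0,T)}$, such that for every $q$ in
\[
\Sigma:=\{q\in\C\colon |q|>R_0,\ |\arg q|<3\pi/4\}
\]
equation \eqref{eq-Z} has exactly one solution on $[0,+\infty[$ with $Z(0)=q$ and $|Z'-1|\le\sigma_0$. This solution satisfies $|Z'(t)-1|\le C/(|q|+t)$, and $p^{+}(q):=Z'(0)$ is holomorphic in $q$ and in $a$.
\end{lemma}

The proof is in Appendix~\ref{appendix-A}. Replacing $Z(t)$, $a(t)$ by $-Z(-t)$, $a(-t)$, we get the same statement on $]-\infty,0]$ for $q\in-\Sigma$, and we call $p^{-}(q)$ the corresponding value of $Z'(0)$. We say that $a$ is \emph{reflectionless} if
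\[
p^{+}(ir)=p^{-}(ir),\quad\text{for all large $r>0$.}
\]
By analyticity the equality then holds for all $r>R_0$. The property is invariant under dilations of time. A weight with $\bar a>0$ is called reflectionless if $a/\bar a$ is.

Our two main results are the following.

\begin{theorem}\label{th-main}
Let $a$ be a locally integrable $T$-periodic function with $\bar a>0$. If $a$ is not reflectionless, the origin of \eqref{syst} is Lyapunov unstable.
\end{theorem}

\begin{theorem}\label{th-borg}
Let $a\ge0$ be a locally integrable $T$-periodic function with $\bar a>0$. If $a$ is reflectionless, then $a$ is constant almost everywhere.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th-intro}]
If $a$ is a positive constant, $E$ is a positive definite first integral. The rest of (i) follows from the two theorems.

For (ii), let $a_\mu=a^{+}-\mu a^{-}$ and $0<\mu_1<\mu^{\#}$. By Lemma~\ref{lem-local} applied to $a_\mu/\bar a_\mu$, the function $p^{+}(ir)-p^{-}(ir)$ is holomorphic in $\mu$ near $[0,\mu_1]$ for every $r>R_0$, with $R_0$ independent of $\mu$. If infinitely many $a_\mu$ with $\mu\in[0,\mu_1]$ were reflectionless, $a_0=a^{+}$ would be reflectionless too. This is excluded by Theorem~\ref{th-borg}. Hence Theorem~\ref{th-main} applies to all but finitely many $\mu\in[0,\mu_1]$.

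If $\mu>\mu^{\#}$, take the solution $Z$ on $]-\infty,0]$ for the weight $a_\mu/\bar a_\mu$, with $Z(0)<-R_0$. It is real, and $x=0$, $y=(9|\bar a_\mu|Z^{2})^{-1/6}$ is a non-trivial solution of \eqref{syst} which tends to the origin as $t\to-\infty$. So the origin is unstable.
\end{proof}

\begin{remark}
The exponents in \eqref{def-W} serve two purposes: near the origin $x$ moves more slowly than $y$, and $y^{2}$ is integrable at a complex singularity. The second property fails for cubic forces, which our proof does not cover. We also do not know whether sign-changing reflectionless weights exist.\hfill$\lhd$
\end{remark}

\subsection{Formal stability}

Let $\Phi$ be the Poincar\'e map of \eqref{syst}, defined near the origin of $\R^4$.

\begin{proposition}
Let $\bar a>0$. For every $n\ge16$ there is a polynomial $E_n$ such that, near the origin,
$E_n=E\,(1+O(E^{3/8}))$ and $E_n\circ\Phi-E_n=O(E^{n/16})$.
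\end{proposition}

\begin{proof}
Give $x,y,x',y'$ the degrees $1,2,8,8$. A monomial of degree $k$ is then $O(E^{k/16})$. The functions $\frac12|u'|^2$ and $W$ have degree $16$, and the Poisson bracket with either of them raises the degree by at least $6$. Hence the Magnus expansion converges as a formal series. It represents $\Phi$ as the time-$T$ map of a formal Hamiltonian, equal to $E$ plus terms of degree at least $22$. Let $E_n$ be its truncation at degree $n$.
\end{proof}

In particular, the time needed to double a small energy $E$ exceeds every power of $1/E$.

\section{Geometric setting and strategy of the proof}\label{section-3}

In this section and the next, $\bar a=1$ and $a$ is not reflectionless. Let $\delta>0$ be small. The letters $c,C$ denote positive constants independent of $\delta$. We set
\[
\eps=\delta^{6},\qquad \kappa=\exp(-\delta^{-13/2}),
\]
and call a quantity \emph{negligible} if it is $O(\exp(-c\delta^{-7}))$. A negligible quantity remains so when divided by any fixed power of $\kappa$.

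Replacing $(x(t),y(t))$ by $(\delta x(\eps t),\delta^{2}y(\eps t))$ turns \eqref{syst} into
\begin{equation}\label{scaled}
\begin{cases}
\,x''=-\delta^{2}\alpha(t)\,(8x^{15}-6x^{11}y^{2}),\\
\,y''=\alpha(t)\,(x^{12}y-4y^{7}),
\end{cases}
\qquad \alpha(t):=a(t/\eps).
\end{equation}
We shall repeatedly use that
\begin{equation}\label{avg}
B(t):=\int_0^t(\alpha-1)=O(\eps),\qquad \int_t^{t+\eps T}|\alpha|=O(\eps).
\end{equation}
Put $\eta=x'/\delta$ and $H=\frac12(\eta^{2}+(y')^{2})+W(x,y)=\delta^{-16}E$. Now $\Phi$ is the time-$\eps T$ map of \eqref{scaled}.

Let $P$ be the restriction of $\Phi$ to the invariant plane $\Pi=\{y=y'=0\}$. Let $h_0=\frac12(\eta^2+x^{16})$ and $\nu=\delta^{7}T$, and denote by $\phi^s_h$ the flow of a Hamiltonian $h(x,\eta)$. In the original time the equations on $\Pi$ are $\dot x=\delta^7\eta$, $\dot\eta=-8\delta^7a\,x^{15}$. So on every fixed complex ball $P$ is analytic and symplectic, and $P=\phi^{\nu}_{h_0}+O(\nu^{2})$. The frequency of $h_0$ is a positive multiple of $h_0^{7/16}$. Two classical theorems therefore apply for small $\delta$.
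\begin{itemize}
\item By Moser's small twist theorem \cite{Mo62,SiMo}, $P$ has an invariant curve around the origin in each of the annuli $0.4<h_0<0.45$ and $0.55<h_0<0.6$.
\item By the interpolation theorem for near-identity symplectic maps \cite{BeGi,Ne}, there is a real-analytic $h=h_0+O(\nu)$ such that $P-\phi_h^{\nu}$ is negligible on the complex ball of radius $3$.
\end{itemize}
In the energy-angle variables $(h,\varphi)$ of $h$, an induction on $n$ gives
\begin{equation}\label{twist}
P^{n}(h,\varphi)=(h,\varphi+n\nu\,\omega(h))+\text{negligible},\qquad |n|\le\kappa^{-3},
\end{equation}
for real $h$ near $\frac12$ and small $|\Im\varphi|$. Here $\omega'\ge c$.

Let $x_\rho\approx1$ solve $h(x_\rho,0)=\frac12+8\delta^{2}\rho$. We use $(\rho,z)$ as the coordinates of the point $b=\phi_h^{\delta z}(x_\rho,0)$. On bounded sets of $\C^2$,
\begin{equation}\label{chart}
\begin{gathered}
x=1+\delta^{2}(\rho-4z^{2}+o(1)),\qquad x'=\delta^{2}(-8z+o(1)),\\
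P(\rho,z)=(\rho,z+\eps T)+\text{negligible}.
\end{gathered}
\end{equation}
Finally, let
\[
y_0(t)=(\cosh3t)^{-1/3},\qquad\theta_*=\frac38\int_\R y_0^{2},\qquad\Lambda=[\theta_*+1,\theta_*+2].
\]
The function $y_0$ is the positive even pulse of $y''=y-4y^{7}$.

In Section~\ref{section-4} we prove the following properties for all small $\delta$.
\begin{enumerate}[leftmargin=38pt,labelsep=8pt]
\item[$(\mathscr H_0)$] The plane $\Pi$ is normally hyperbolic along the compact annulus between the two invariant curves. Hence \cite{HPS} each point $b$ of this annulus has a strong stable curve $\mathcal W^{s}(b)$ and a strong unstable curve $\mathcal W^{u}(b)$, depending continuously on $b$.
\item[$(\mathscr H_S)$] On a neighborhood of $[-1,1]\times\Lambda$ there is a $C^1$ map $S=(\rho^{+},z^{+})$, which tends in $C^{1}$ to $(\rho,z-2\theta_*)$ as $\delta\to0$. The curve $\mathcal W^{u}(b)$ crosses transversally, at a point $\hat b\in\mathcal W^{s}(Sb)$, a $C^1$ hypersurface formed by arcs of the curves $\mathcal W^s(\tilde b)$ with $\tilde b$ near $Sb$.
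\item[$(\mathscr H_\kappa)$] For every $\rho\in[-1,1]$, the function $\rho^{+}(\rho,\cdot)-\rho$ takes on $\Lambda$ a value larger than $\kappa$ and a value smaller than $-\kappa$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{th-main}]
Suppose that the origin is stable. Then it has an arbitrarily small open neighborhood $U\subset\R^4$ with $\Phi(U)\subset U$. Fix a small $P$-invariant disc in $\Pi$. Let $\mathcal A_0$ be the set of its points $b\ne0$ such that $\mathcal W^{s}(b)$ meets $U$, and let $\mathcal A$ be the closure of $\mathcal A_0$. The set $\mathcal A_0$ is open, contains a punctured neighborhood of the origin, and satisfies $P(\mathcal A_0)\subset\mathcal A_0$. Since the invariant curves exist for every small $\delta$, the energy varies by a factor less than $2$ along each orbit in the disc. So $E\le2\sup_UE$ on $\mathcal A$.

We claim that $Sb\in\mathcal A$ whenever $b\in\mathcal A$ is in the domain of $S$. By continuity and Poincar\'e's recurrence theorem, we may assume that $b\in\mathcal A_0$ and that $b$ is recurrent. Take $p\in U\cap\mathcal W^{s}(b)$. Through a high iterate of $p$, draw a short arc in $U$ tangent to the unstable cone field. Its iterates are expanded and stay tangent to the cones, provided that we cut them to a fixed small length around the orbit of $p$. Fix $j\ge0$ and consider times at which the orbit of $p$ tends to $P^{-j}b$. Along a subsequence, the arcs converge to an arc through $P^{-j}b$ whose backward iterates contract at the strong rate. This is a local piece of $\mathcal W^{u}(P^{-j}b)$. Applying $\Phi^{j}$, we see that every compact arc of $\mathcal W^{u}(b)$ is a uniform limit of arcs contained in $U$. By $(\mathscr H_S)$ these arcs meet the strong stable curves of points arbitrarily close to $Sb$. The claim follows.

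Let $\mathcal A_1$ be the path component of the origin in $\mathcal A$. Define $\delta$ by $\sup_{\mathcal A_1}E=\frac12\delta^{16}$; it is small if $U$ is small. Then $\rho_*:=\sup_{\mathcal A_1}\rho=o(1)$, where $\rho=(h-\frac12)/(8\delta^2)$.

The set $\mathcal A_1$ contains a path which crosses the band $\rho_*-2\kappa^{2}\le\rho\le\rho_*-\kappa^{2}$ without leaving it. By \eqref{twist}, either this path or its iterate of order $\lfloor\kappa^{-3}\rfloor$ winds at least twice around the origin. Hence $\mathcal A_1$ contains a path $\beta$ which crosses from left to right the rectangle
\[
|z|\le\theta_*+3,\qquad|\rho-\rho_*|\le3\kappa^{2}.
\]
Let $\beta_1$ be a subpath on which the range of $z$ is $\Lambda$. By $(\mathscr H_\kappa)$ and the uniform Lipschitz continuity of $S$, the path $S(\beta_1)\subset\mathcal A$ has a point with $\rho>\rho_*+\kappa/2$ and a point with $\rho<\rho_*-\kappa/2$. It lies in $|z|<\theta_*+3$, so it meets $\beta$. Thus $S(\beta_1)\subset\mathcal A_1$, which contradicts the definition of $\rho_*$.
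\end{proof}

\section{Qualitative results}\label{section-4}

In this section solutions of \eqref{scaled} may be complex-valued, but time is always real.

\subsection{Solutions close to the invariant plane}\label{section-4.1}

We call a solution $X$ of $X''=-8\delta^{2}\alpha X^{15}$ \emph{admissible} on an interval if there
\[
|h_0(X,X'/\delta)-\tfrac12|\le\tfrac14,\qquad|\Im X|+|\Im X'/\delta|\le\delta^{1/2}.
\]
Let $X_b$ be the solution with initial point $b=(\rho,z)$ at $t=0$, where $b$ ranges in a bounded set. It is admissible on $[-L,L]$ in each of the following cases:
\begin{itemize}
\item[(A1)] $b$ is real and $L$ is arbitrary (by the invariant curves);
\item[(A2)] $|\Im b|=O(e^{-C_1\delta L})$, for a suitable constant $C_1$ (by (A1), \eqref{chart} and Gronwall's lemma);
\item[(A3)] $\rho$ is real, $z$ is complex and $L=\delta^{-7}$ (by \eqref{twist}).
\end{itemize}

\begin{lemma}\label{lem-linear}
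There exist $\ell,c_0>0$ such that the following holds for small $\delta$. Let $X$ be admissible on $[-L,0]$, with $L\ge L_0:=2\ell/\delta$. Then the solution of
\[
m'=\alpha X^{12}-m^{2},\qquad m(-L)=1,
\]
exists on $[-L,0]$ and satisfies $|m|\le C$, $\Re m\ge c\delta$, and
\begin{equation}\label{rate}
\int_s^t\Re m\ge c_0(t-s),\quad\text{whenever $t-s\ge\ell/\delta$.}
\end{equation}
If $X=X_b$ with $b$ bounded, then $\psi(t):=\exp\int_0^tm$ satisfies $|\psi(t)|\le e^{c_0t}$ on $[-L,0]$, and $m\to1$ locally uniformly as $\delta\to0$.
\end{lemma}

\begin{proof}
We can write $X^{12}=V+O(\eps)$ with $V$ bounded and $|\arg V|\le\pi/8$: take $V=X^{12}$ where $|\Re X|\ge40\delta^{1/2}$, and $V=0$ elsewhere. By \eqref{avg}, on intervals of length $O(1/\delta)$ the function $X$ is close to a real solution of the averaged equation with $\frac14\le h_0\le\frac34$. So there is $\ell$ such that every interval of length $\ell/\delta$ contains an interval of length $c/\delta$ on which $\Re V\ge c$. We call the latter intervals good.

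The function $n=m-BX^{12}$ satisfies $n'=V-n^{2}+O(\eps)$ as long as it is bounded. We show that it stays in the region
\[
|n|\le C,\qquad|\arg n|\le\pi/4,\qquad\Re n\ge\delta^{2}.
\]
If $C$ is large, $|n|$ decreases where $|n|=C$. Where $|\arg n|=\pi/4$, we have $|\arg n|'\le-\delta^{2}+O(\delta^{4})<0$. Finally, in this region
\[
(\Re n)'\ge\Re V-2(\Re n)^{2}.
\]
Hence $\Re n\ge c$ on each good interval after a bounded time, and $1/\Re n$ grows at rate at most $2$ everywhere. It follows that $\Re n\ge c\delta>\delta^2$, and that \eqref{rate} holds.

For $X=X_b$ an interval $[-c/\delta,0]$ is good, which gives the bound on $\psi$ after decreasing $c_0$. Every limit of $n$ is a bounded solution of $n'=1-n^{2}$ on $]-\infty,0]$ with $\Re n\ge c$, so it equals $1$.
\end{proof}

Along $\Pi$ the linearization of \eqref{scaled} splits into a tangential part, which grows at most like $e^{C\delta|t|}$, and the normal part $\psi''=\alpha X^{12}\psi$. Letting $L\to\infty$ in Lemma~\ref{lem-linear}, and then reversing time, we see that the normal part has an exponential dichotomy with rate $c_0$ along real orbits. This proves $(\mathscr H_0)$.

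Let $X=X_b$ be admissible on $[-L,0]$, with $L\ge L_0$. For $w\in\C$ put $A=2^{1/3}e^{w}$, and let $\gamma^{u}_L(\cdot\,;b,w)=(x,y)$ be the solution of \eqref{scaled} with
\[
(x,x',y,y')=(X,X',A\psi,A\psi')\quad\text{at $t=-L$.}
\]
It is holomorphic in $(b,w)$. We describe it by means of
\[
\xi=\frac{x-1}{\delta^{2}},\qquad\mathcal E=\frac{H-1/2}{8\delta^{2}},\qquad J(r)=6\int_{-\infty}^{r}(r-s)\,y_0(s)^{2}\dd s.
\]
For complex arguments, $y_0$ and $J$ are continued from the left along horizontal half-lines.

\begin{lemma}\label{lem-leaf}
Let $b$ and $w$ range in bounded sets. The following hold uniformly in $L$.
\begin{itemize}
\item[(i)] There is $t_1>0$ such that $\gamma_L^u$ exists on $[-L,-t_1]$ and satisfies there
\[
\delta^{-2}\bigl(|x-X|+|x'-X'|\bigr)+|y|^{2}+|y'|^{2}\le Ce^{2c_0t}.
\]
If $X$ is admissible on $[-L',0]$ with $L'>L$, then $\gamma^u_{L'}-\gamma^u_L$ and its time derivative are $O(e^{-c_0L/3})$ on $[-L,-t_1]$.
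\item[(ii)] As $\delta\to0$,
\[
y\to y_0(t+w),\qquad\xi\to\rho-4(t+z)^{2}+J(t+w),
\]
together with the first time derivatives. The convergence is uniform on compact sets of pairs $(t,w)$, $t\le0$, for which $\cosh3(s+w)\ne0$ for all $s\le t$. On such sets $\mathcal E\to\rho$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $x=X+\delta^{2}\chi$ and $y=A\psi(1+g)$. The initial value problem becomes
\begin{align*}
\chi(t)&=\int_{-L}^t(t-s)\,\alpha\,\bigl[6x^{11}y^{2}-8(x^{15}-X^{15})\bigr]\dd s,\\
g(t)&=\int_{-L}^tG(t,s)\,\alpha\,\bigl[(x^{12}-X^{12}-4y^{6})(1+g)\bigr]\dd s,
\end{align*}
where $G(t,s)=\int_s^t\psi(s)^{2}\psi(r)^{-2}\dd r$. Since $|\psi|$ increases, $|G|\le t-s$. For $|\chi|+|g|\le1$ the brackets are $O(\delta^{2}|\chi|+e^{2c_0s})$, with Lipschitz constant $O(\delta^{2}+e^{2c_0s})$. So, for $t_1$ large and $\delta$ small, the right-hand side preserves a set $\{|\chi|+|g|\le Ce^{2c_0t}\}$ of functions on $[-L,-t_1]$. It is a contraction for both norms
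\[
\|(\chi,g)\|_k=\sup_t e^{-kc_0t}(|\chi|+|g|),\qquad k=1,2.
\]
This gives the first estimate.

For two lengths $L<L'$, the difference $d$ of the Riccati solutions satisfies $d'=-(m_L+m_{L'})d$. By \eqref{rate}, $d=O(e^{-c_0L/2})$ on $[-L/2,0]$, so there $\psi$ and $G$ change by a relative amount $O(Le^{-c_0L/2})$ with respect to the bounds above. The integrals over $s\le-L/2$ have norm $\|\cdot\|_1$ of order $e^{-c_0L/2}$. Hence the two fixed points differ by $O(Le^{-c_0L/2})$ in this norm, and (i) follows.

By \eqref{avg}, Ascoli's theorem and the exponential bounds, we can pass to the limit in the integral equations. Every limit satisfies $y''=y-4y^{7}$ and $\chi''=6y^{2}$, with $y\sim Ae^{t}$ and $\chi\to0$ as $t\to-\infty$. Thus $y=y_0(t+w)$ and $\chi=J(t+w)$. By \eqref{chart}, $(X-1)/\delta^{2}\to\rho-4(t+z)^{2}$. For $t\ge-t_1$ the convergence follows from \eqref{avg} and Gronwall's lemma, as long as the limit solution exists.

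Finally, let $K=W(x,y)-W(X,0)$. Then $(H-h_0(X,X'/\delta))'=(1-\alpha)K'$, with $|K'|\le Ce^{2c_0t}$ and $|K''|\le C(1+|\alpha|)e^{2c_0t}$. An integration by parts gives $H-h_0(X,X'/\delta)=O(\eps)$. Since $\eps=o(\delta^2)$, we obtain $\mathcal E\to\rho$.
\end{proof}

Reversing time, we get solutions $\gamma^{s}_L(\cdot\,;\tilde b,\tilde w)$ for $t\ge0$, where $\tilde b=(\tilde\rho,\tilde z)$. They are parametrized so that
\[
y\to y_0(t+\tilde w),\qquad\xi\to\tilde\rho-4(t+\tilde z)^{2}+J(-t-\tilde w),\qquad\mathcal E\to\tilde\rho,
\]
with $y_0$ continued from the right. Superscripts $u$ and $s$ will distinguish the two families. We have $J(r)-J(-r)=16\theta_*r$ for $|\Im r|<\pi/6$. Therefore, if
\[
\tilde\rho=\rho,\qquad\tilde w=w,\qquad z=w+\theta,\qquad\tilde z=\tilde w-\tilde\theta,
\]
the limit of $(\xi^{u}-\xi^{s},(\xi^{u}-\xi^{s})')$ at $t=0$ is
\begin{equation}\label{def-M}
M_w(\theta,\tilde\theta)=\bigl(4(\tilde\theta^{2}-\theta^{2})+8(2\theta_*-\theta-\tilde\theta)w,\ 8(2\theta_*-\theta-\tilde\theta)\bigr).
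\end{equation}
For every $w\in\C$, the only zero of $M_w$ is $(\theta_*,\theta_*)$, and it is non-degenerate.

\subsection{Real homoclinic solutions}\label{section-4.2}

\begin{lemma}\label{lem-S}
Property $(\mathscr H_S)$ holds. Moreover, $\widehat{Pb}=\Phi(\hat b)$ and $SPb=PSb$.
\end{lemma}

\begin{proof}
Let $\Gamma^{u}_L(b,w)$ be the value of $(y,\xi,\xi',\mathcal E)$ at $t=0$. These four functions are coordinates where $y'<0$, which is the case for real $w$ near $[1,2]$.

By (A2) and Lemma~\ref{lem-leaf}, the map $\Gamma^u_{L_0}$ is holomorphic on a fixed complex neighborhood of the real parameters, and it converges there as $\delta\to0$. For $L\ge L_0$, we have $\Gamma^u_{L+1}-\Gamma^u_L=O(e^{-c_0L/4})$ on a complex neighborhood of width $e^{-C\delta L}$. By Cauchy's estimates, $\Gamma^{u}_\infty=\lim_L\Gamma^u_L$ exists for real parameters, is of class $C^{1}$, and has the same $C^{1}$ limit as $\Gamma^u_{L_0}$.

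The same argument at time $t$, starting from $L=\max\{L_0,|t|\}$, shows that the derivatives of $(\gamma^{u}_\infty,(\gamma^u_\infty)')(t)$ with respect to $(b,w)$ are $O(e^{C\delta|t|})$. By Lemma~\ref{lem-leaf}(i), $\Gamma^u_\infty(b,w)\in\mathcal W^{u}(b)$. The stable family is treated in the same way.

Consider the equation $\Gamma^{u}_\infty(b,w)=\Gamma^{s}_\infty(\tilde b,\tilde w)$ in the unknowns $(w,\tilde b,\tilde w)$. In the limit it reads $\tilde w=w$, $\tilde\rho=\rho$, $M_w(\theta,\tilde\theta)=0$. It has the non-degenerate solution
\[
w=\tilde w=z-\theta_*,\qquad\tilde b=(\rho,z-2\theta_*).
\]
For small $\delta$ the implicit function theorem gives a locally unique solution, and we set $Sb=\tilde b$. The invertibility of the Jacobian is the required transversality. By construction,
\[
\gamma^u_L(t+\eps T;b,w)=\gamma^u_{L+\eps T}(t;Pb,w+\log\psi(\eps T)),
\]
and similarly for $\gamma^s_L$. So the last assertion follows from local uniqueness.
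\end{proof}

The next lemma is a form of the exactness of scattering maps \cite{DLS}.

\begin{lemma}\label{lem-flux}
If the conclusion of $(\mathscr H_\kappa)$ fails for some $\rho\in[-1,1]$, then
\begin{equation}\label{small}
|\rho^{+}(\rho,z)-\rho|\le C\sqrt\kappa,\quad\text{for all $z\in\Lambda$.}
\end{equation}
\end{lemma}

\begin{proof}
Let $\lambda=\delta^{-1}\eta\dd x+y'\dd y$ and write $\Phi^{*}\lambda-\lambda=\mathrm d\mathcal G$. For a path $\beta$ from a point $p$ to $\Phi(p)$, set $\mathcal F(\beta)=\int_\beta\lambda-\mathcal G(p)$. Then $\mathcal F(\Phi\beta)=\mathcal F(\beta)$.

Let $\beta\subset\Pi$ go from $b$ to $Pb$, and let $\hat\beta$ be the corresponding path of homoclinic points. At a time $t=-n\eps T$, the iterates of $\beta$ and $\hat\beta$ are at distance $O(e^{-c_0|t|})$ and have length $O(e^{C\delta|t|})$. Letting $n\to\infty$ gives $\mathcal F(\beta)=\mathcal F(\hat\beta)$. Likewise $\mathcal F(\hat\beta)=\mathcal F(S\beta)$.

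On $\Pi$ we have $\lambda=8\delta^{2}\rho\dd z+\mathrm dF$ for some function $F$. Hence $\mathcal F(\beta)=8\delta^{2}\int_\beta\rho\dd z+k(b)$, where $k=F\circ P-F-\mathcal G$. The form $\mathrm dk=8\delta^{2}(\rho\dd z-P^{*}(\rho\dd z))$ is negligible, by \eqref{chart} and Cauchy's estimates. So $\int_{S\beta}\rho\dd z-\int_\beta\rho\dd z$ is negligible. Take for $\beta$ the segment from $(\rho,z_1)$ to $(\rho,z_1+\eps T)$, followed by a negligible segment to $P(\rho,z_1)$. We find that
\[
\int_{z_1}^{z_1+\eps T}(\rho^{+}-\rho)\,\partial_zz^{+}\dd z\quad\text{is negligible.}
\]
Recall that $\partial_zz^{+}\to1$. If $\rho^{+}-\rho\le\kappa$ on $\Lambda$, or $\rho^{+}-\rho\ge-\kappa$ on $\Lambda$, it follows that $\int_\Lambda|\rho^{+}-\rho|\le C\kappa$. Since $\rho^{+}$ is uniformly Lipschitz, \eqref{small} holds.
\end{proof}

\subsection{Complex solutions}\label{section-4.3}

Property $(\mathscr H_\kappa)$ now follows from the next result, which is the core of the proof.

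\begin{proposition}\label{prop-complex}
Suppose that \eqref{small} holds along a sequence $\delta\to0$, with $\rho=\rho_\delta\in[-1,1]$. Then $a$ is reflectionless.
\end{proposition}

\begin{proof}
We use the solutions $\gamma^u_L$ and $\gamma^s_L$ with $L=\delta^{-7}$ and $\tilde\rho=\rho$. By (A3), the parameters $z,w,\tilde z,\tilde w$ may be complex.

\smallskip
\noindent\textit{Step 1. Away from the singularity.}
Let $\mathcal O$ be a relatively compact domain in $\{w\ne0\colon|\Im w|<\pi/6\}$ which contains $[\frac54,\frac74]$. There $y_0'\ne0$. By \eqref{def-M} and the implicit function theorem, the three equations
\begin{equation}\label{match}
y^{u}=y^{s},\qquad\xi^{u}=\xi^{s},\qquad(\xi^{u})'=(\xi^{s})'\qquad\text{at $t=0$}
\end{equation}
determine $(\tilde w,\theta,\tilde\theta)$, near $(w,\theta_*,\theta_*)$, as a holomorphic function of $w\in\mathcal O$. The remaining mismatch $(y^{u}-y^{s})'(0)$ is then a bounded holomorphic function of $w$.

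For real $w\in[\frac54,\frac74]$, consider the homoclinic solution of Lemma~\ref{lem-S} with this value of $w$. Replacing $\rho^{+}$ by $\rho$ and $L=\infty$ by $L=\delta^{-7}$ changes its data at $t=0$ by $O(\sqrt\kappa)$, because of \eqref{small}. So its parameters are within $O(\sqrt\kappa)$ of the solution of \eqref{match}, and the mismatch is $O(\sqrt\kappa)$ on $[\frac54,\frac74]$. By the two-constants theorem,
\begin{equation}\label{outer}
|(y^{u}-y^{s})'(0)|\le\kappa^{c}\quad\text{on each compact subset of $\mathcal O$.}
\end{equation}

\smallskip
\noindent\textit{Step 2. A priori bounds near the singularity.}
Let $w_*=-i\pi/6$ and $Z=\frac i3y^{-3}$. For $y=y_0(t+w_*+\zeta)$ one has $Z=\frac13\sinh3(t+\zeta)$. The second equation in \eqref{scaled} becomes
\begin{equation}\label{eq-Zfull}
ZZ''=\tfrac43\bigl((Z')^{2}-\alpha\bigr)-3\alpha x^{12}Z^{2},
\end{equation}
that is,
\begin{equation}\label{identity}
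\bigl(Z^{-8/3}(Z'-1)\bigr)'=-\tfrac43Z^{-11/3}\bigl[(Z'-1)^{2}+\alpha-1\bigr]-3\alpha x^{12}Z^{-5/3}.
\end{equation}
We shall fix, in this order, a small $\sigma\le\sigma_0$, a large $R\ge R_0$ and a small $\tau$. Let
\[
D=\bigl\{q\in\C\colon R\eps<|q|<\tau/8,\ |\arg(-iq)|<10\pi/21\bigr\}.
\]
Let $\Omega^{u}$ be the open set of pairs $(\zeta,\theta)$, with $|\zeta|<\tau/2$ and $|\theta-\theta_*|<\theta_*/2$, such that the solution $\gamma^u_L$ with $w=w_*+\zeta$ and $z=w+\theta$ exists up to $t=0$ and satisfies
\[
Z(0)\in D,\qquad y\ne0,\quad|x|<2,\quad|Z'-1|<\sigma\quad\text{on $[-\tau,0]$.}
\]
Define $\Omega^{s}$ in the same way, with $\tilde w=w_*+\tilde\zeta$, $\tilde z=\tilde w-\tilde\theta$ and the interval $[0,\tau]$.

Let $(\zeta,\theta)\in\Omega^{u}$. Lemma~\ref{lem-leaf} applies at $t=-\tau$ and gives
\[
Z(-\tau)=\zeta-\tau+O(\tau^{3})+o(1),\qquad Z'(-\tau)=1+O(\tau^{2})+o(1).
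\]
Hence $|Z(0)-\zeta|\le2\sigma\tau$, and so $|\zeta|\le\tau/4$.

For $\sigma$ small, $|Z(t)|$ is comparable to $|Z(0)|+|t|$ on $[-\tau,0]$, with absolute constants. We integrate \eqref{identity} from $-\tau$ to $t$, treating the term with $\alpha-1$ by parts and using \eqref{avg}. This yields
\[
|Z'(t)-1|\le C(\sigma^{2}+R^{-1}+\tau^{2})+o(1),
\]
with $C$ independent of $\sigma$, $R$ and $\tau$. We choose the constants so that $|Z'-1|\le\sigma/2$.

Moreover, $|y|^{2}=|3Z|^{-2/3}\le C(\eps+|t|)^{-2/3}$. By the first equation in \eqref{scaled}, $(\xi,\xi')$ varies by $O(\tau^{1/3})$ on $[-\tau,0]$. In particular $x=1+O(\delta^{2})$. For the same reason $J$ and $J'$ are H\"older continuous with exponent $\frac13$ up to $\pm w_*$. The same bounds hold on $\Omega^{s}$, and therefore
\begin{equation}\label{M-est}
\bigl(\xi^{u}-\xi^{s},(\xi^{u}-\xi^{s})'\bigr)(0)=M_{w_*}(\theta,\tilde\theta)+O(\tau^{1/3})+o(1).
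\end{equation}

\smallskip
\noindent\textit{Step 3. Continuation to $D$.}
Consider the holomorphic map
\[
\Psi=\bigl(Z^{u},Z^{s},\xi^{u}-\xi^{s},(\xi^{u}-\xi^{s})'\bigr)(0)\colon\ \Omega^{u}\times\Omega^{s}\to\C^{4}.
\]
Let $\mathcal V=D\times D\times\mathcal B$, where $\mathcal B\subset\C^{2}$ is a small fixed ball around $0$. For $\tau$ small, \eqref{M-est} forces $|\theta-\theta_*|\le\theta_*/4$ and $|\tilde\theta-\theta_*|\le\theta_*/4$ on $\Psi^{-1}(\mathcal V)$. Thus, over a compact subset of $\mathcal V$, the solutions are bounded and all the inequalities defining $\Omega^u$ and $\Omega^s$ hold with a margin. Consequently $\Psi\colon\Psi^{-1}(\mathcal V)\to\mathcal V$ is proper.

We compute its degree at $(q_1,q_1,0,0)$, where $q_1=i\tau/16$. The solutions in this fiber are bounded uniformly in $\delta$. As $\delta\to0$, their parameters must therefore tend to $\zeta=\tilde\zeta=\zeta_1$ and $\theta=\tilde\theta=\theta_*$, where $\sinh3\zeta_1=3q_1$. By Lemma~\ref{lem-leaf}, a fixed neighborhood of this point lies in $\Omega^u\times\Omega^s$, and $\Psi$ converges there to a local biholomorphism. So the degree is one, and $\Psi$ is a biholomorphism of $\Psi^{-1}(\mathcal V)$ onto $\mathcal V$.

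We can now define a holomorphic function on the whole of $D$ by
\[
\Delta(q)=(Z^{u}-Z^{s})'(0)\quad\text{at the point $\Psi^{-1}(q,q,0,0)$.}
\]
It satisfies $|\Delta|\le1$. Choosing $\mathcal O$ so that it contains $w_*+\zeta_1$, we get from \eqref{outer} that $|\Delta|\le\kappa^{c}$ on a small fixed closed disc $D_1$ around $q_1$.

\smallskip
\noindent\textit{Step 4. The limit equation.}
Let $k=21/20$. At a point $q\in D$ with $|q|\le\tau/32$, the harmonic measure of $\partial D_1$ in $D\setminus D_1$ is at least
\[
c\,\Re\bigl[(-iq)^{k}-(R\eps)^{2k}(-iq)^{-k}\bigr].
\]
Indeed, this holds on the arc $|q|=\tau/32$ by Hopf's lemma, and the displayed function is harmonic and vanishes on the two rays and on the inner arc. Fix $r>2R$. By the two-constants theorem,
\[
\log|\Delta(i\eps r)|\le-c\,\delta^{-13/2}\eps^{21/20}=-c\,\delta^{-1/5}\to-\infty.
\]
Take the solutions corresponding to $q=i\eps r$. By \eqref{eq-Zfull}, along a subsequence the functions $\eps^{-1}Z^{u}(\eps t)$ and $\eps^{-1}Z^{s}(\eps t)$ converge in $C^{1}_{\mathrm{loc}}$ to solutions of \eqref{eq-Z} on $]-\infty,0]$ and on $[0,+\infty[$, respectively. Both limits satisfy $Z(0)=ir$ and $|Z'-1|\le\sigma_0$, and they have the same derivative at $0$. Hence $p^{-}(ir)=p^{+}(ir)$.
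\end{proof}

\section{Examples}\label{section-5}

\subsection{Harmonic modulation}
By Theorem~\ref{th-intro}(i), the origin of
\[
\begin{cases}
\,x''+(1+k\cos\omega t)\,(8x^{15}-6x^{11}y^{2})=0,\\
\,y''+(1+k\cos\omega t)\,(4y^{7}-x^{12}y)=0
\end{cases}
\]
is unstable for every $\omega>0$ and $0<|k|\le1$. For $|k|>1$ the weight is indefinite. Since $p^{\pm}$ are holomorphic in $k$, the origin is still unstable for all $k$ outside a discrete set, which does not depend on $\omega$.

\subsection{Systems with two weights}
Consider the vector analogue of the model system in \cite{FeSaZa},
\[
u'=b(t)v,\qquad v'=-a(t)\nabla W(u),
\]
with $a,b$ continuous and $T$-periodic, $b>0$, $a\ge0$ and $a\not\equiv0$. Taking $\int_0^tb$ as the new time, we see that the origin is stable if and only if $a/b$ is constant.

\subsection{Higher dimensions}
Theorem~\ref{th-intro} holds in $\R^{N}$, for every $N\ge2$, with the potential $W(u_1,u_2)+u_3^{4}+\dots+u_N^{4}$. Indeed, the plane of the first two coordinates is invariant.

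\appendix
\section{A Borg-type theorem for the limit equation}\label{appendix-A}

We begin with the local result.

\begin{proof}[Proof of Lemma~\ref{lem-local}]
For a continuous function $f$ on $[0,+\infty[$ with $\|f\|_\infty\le2\sigma_0$, let $Z(t)=q+t+\int_0^tf$. If $\sigma_0$ is small and $q\in\Sigma$, then $Z$ avoids the negative real axis and $|Z(t)|$ is comparable to $|q|+t$. Equation \eqref{eq-Z} can be written as $(Z^{-8/3}f)'=-\frac43Z^{-11/3}(f^{2}+a-1)$. So $Z$ is a solution if and only if
\[
f(t)=\mathcal Tf(t):=\tfrac43Z(t)^{8/3}\int_t^{\infty}Z^{-11/3}\,(f^{2}+a-1)\dd s.
\]
Integrating the term with $a-1$ by parts, we get
\[
|\mathcal Tf(t)|\le C_0\sup_{s\ge t}|f(s)|^{2}+\frac{C}{|q|+t},
\]
where $C_0$ is absolute. For $\sigma_0$ small and $R_0$ large, the holomorphic map $\mathcal T$ sends the ball of radius $2\sigma_0$ into the ball of radius $\sigma_0/2$. By Cauchy's estimates it is a contraction of the ball of radius $\sigma_0$. All the assertions follow.
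\end{proof}

From now on $a\ge0$ and $\bar a=1$. Let $\mathcal M$ be the set of $(q,p)\in\C^{2}$ such that the solution of \eqref{eq-Z} with $Z(0)=q$, $Z'(0)=p$ exists on $[0,+\infty[$, has $\Re Z>0$ there, and satisfies $Z'\to1$.

\begin{lemma}\label{lem-M}
The following hold.
\begin{itemize}
\item[(i)] For initial data in $\mathcal M$, we have $\Re Z'>0$, and $|\arg Z|$ is non-increasing.
\item[(ii)] There is $R_1$ such that the part of $\mathcal M$ over $\{\Re q>R_1\}$ is the graph of $p^{+}$.
\item[(iii)] Let $(q_0,p_0)\in\overline{\mathcal M}$, with $q_0\ne0$ and either $\Re q_0>0$ or $\Re p_0>0$. Then its solution exists on $[0,+\infty[$ and has $\Re Z>0$ for $t>0$. Moreover, there is an embedded holomorphic disc through $(q_0,p_0)$ whose part over $\{\Re q>0\}$ coincides with $\mathcal M$ near this point.
\end{itemize}
\end{lemma}

\begin{proof}
(i) From \eqref{eq-Z} we obtain
\begin{equation}\label{re-id}
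\bigl(|Z|^{-8/3}\Re Z'\bigr)'=-\tfrac43|Z|^{-14/3}\bigl(|Z'|^{2}+a\bigr)\Re Z\le0.
\end{equation}
Since $\Re Z'>0$ for large $t$, it is positive for all $t$. Let $v=Z^{-1/3}$ and $\vartheta=\arg v\in\mathopen]-\frac\pi6,\frac\pi6\mathclose[$. By \eqref{eq-v}, $(|v|^{2}\vartheta')'=\frac49a|v|^{8}\sin6\vartheta$. Thus $|v|^{2}\vartheta\vartheta'$ is non-decreasing. It tends to $0$, so $\vartheta\vartheta'\le0$.

(ii) The graph is clearly contained in $\mathcal M$. Conversely, let $(q,p)\in\mathcal M$ with $\Re q>R_1$. By (i), $\Re Z>R_1$ for all $t\ge0$. If $|Z'-1|\le\sigma_0$ on $[t_0,+\infty[$, then Lemma~\ref{lem-local} for the weight $a(t_0+\cdot)$ gives $|Z'(t_0)-1|\le C/R_1<\sigma_0$. So the bound propagates back to $t_0=0$, and $p=p^{+}(q)$.

(iii) The limit solution has $\Re Z(t_0)>0$ for all small $t_0>0$. By (i), the functions $v$ of the approximating solutions are uniformly bounded on $[t_0,+\infty[$. Hence the limit $v$ exists on $[0,+\infty[$ and lies in the closed sector $|\arg v|\le\pi/6$. It cannot vanish, since at a zero $v'\ne0$ and $v$ would leave the sector.

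So $Z$ is global, $\Re Z$ is non-decreasing and $|\arg Z|$ is non-increasing. If $\Re Z$ were bounded, $v$ would have a nonzero limit, which is incompatible with \eqref{eq-v} and $\bar a=1$. Hence $\Re Z(nT)>R_1$ for some integer $n$. By (ii), at time $nT$ this solution lies on the graph of $p^{+}$, and so do all nearby solutions from $\mathcal M$. We pull back a small piece of the graph to time $0$ and obtain the disc. By \eqref{re-id}, $\Re Z'>0$ on $[0,nT]$ at its center, hence on all of it if it is small. Therefore its points with $\Re q>0$ belong to $\mathcal M$.
\end{proof}

\begin{proposition}\label{prop-weyl}
The function $p^{+}$ extends holomorphically to $\{\Re q>0\}$, its graph there is $\mathcal M$, and $\Re p^{+}>0$. Likewise, $p^{-}$ extends to $\{\Re q<0\}$, with $\Re p^{-}>0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem-M}(iii), $\mathcal M$ is a closed complex curve in $\{\Re q>0\}\times\C$. On $\mathcal M$ we have $|v(t)|\le(\Re q)^{-1/3}$ for all $t\ge0$. By \eqref{eq-v}, $v'(0)$, and hence $p$, is bounded when $q$ ranges in a compact set. Thus the projection $(q,p)\mapsto q$ is proper. Its degree is one by Lemma~\ref{lem-M}(ii), so $\mathcal M$ is a graph. The sign follows from Lemma~\ref{lem-M}(i), and the statement on $p^{-}$ follows by reversing time.
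\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-borg}]
Let $r_*\ge0$ be the smallest number such that $p^{+}$ and $p^{-}$ glue to a holomorphic function $p$ across $\{ir\colon r>r_*\}$. It is finite because $a$ is reflectionless. Suppose that $r_*>0$.

For $r>r_*$ we have $\Re p(ir)>0$, by the minimum principle. By Lemma~\ref{lem-M}(iii) and its time reversal, the solution with data $(ir,p(ir))$ exists on $\R$, and $\Re Z(t)$ has the sign of $t$. So, for the branch with $V(0)=r^{-1/3}$, the function $V=e^{i\pi/6}Z^{-1/3}$ satisfies
\[
V''=-\tfrac49\,a(t)V^{7},\qquad|\arg V|\le\pi/3\quad\text{on $\R$.}
\]
The derivative $V'(0)$ stays bounded as $r\to r_*$. Otherwise, along a sequence, $V(t/|V'(0)|)$ would converge to a whole straight line contained in the sector. Hence $p(ir)$ has a finite cluster value $p_*$ as $r\to r_*$, with $\Re p_*\ge0$.

If $\Re p_*=0$, the limit solution $V$ is real. It is then non-negative and concave on its maximal interval, so it is global and constant. This is impossible, since $V(0)>0$ and $a\not\equiv0$.

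Thus $\Re p_*>0$, and Lemma~\ref{lem-M}(iii) gives a holomorphic disc through $(ir_*,p_*)$. By Proposition~\ref{prop-weyl}, the projection to $q$ is injective on the part of the disc over $\{\Re q>0\}$. So it is not branched at the center, and $p^{+}$ extends holomorphically to a neighborhood of $ir_*$. The same is true for $p^{-}$. The two extensions agree on a segment of the imaginary axis, so they coincide. This contradicts the definition of $r_*$.

Therefore $r_*=0$. Since $p^{\pm}(\bar q)=\overline{p^{\pm}(q)}$, the function $p$ is holomorphic on $\C\setminus\{0\}$, with positive real part. By Liouville's theorem it is constant, and so $p\equiv1$.

Finally, for large $r$ let $Z$ be the solution on $\R$ with $Z(0)=ir$ and $|Z'-1|\le\sigma_0$. Fix $t_0\in[0,T]$. As $r$ varies, $Z(t_0)$ describes a curve at bounded distance from the positive imaginary axis. On this curve the functions $p^{\pm}$ of the weight $a(t_0+\cdot)$ both equal $Z'(t_0)$. Hence this weight is reflectionless too, and $Z'(t_0)=1$ by what we have proved. Thus $Z'\equiv1$ on $[0,T]$, and \eqref{eq-Z} gives $a=1$ almost everywhere.
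\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar} V.~I.~Arnold, Instability of dynamical systems with several degrees of freedom, Soviet Math. Dokl. 5 (1964) 581--585.

\bibitem{Ba} I.~Baldom\'a, The inner equation for one and a half degrees of freedom rapidly forced Hamiltonian systems, Nonlinearity 19 (2006) 1415--1445.

\bibitem{BeGi} G.~Benettin, A.~Giorgilli, On the Hamiltonian interpolation of near-to-the-identity symplectic mappings with application to symplectic integration algorithms, J. Statist. Phys. 74 (1994) 1117--1143.

\bibitem{Bo} G.~Borg, Eine Umkehrung der Sturm--Liouvilleschen Eigenwertaufgabe, Acta Math. 78 (1946) 1--96.

\bibitem{Bu} G.~J.~Butler, Rapid oscillation, nonextendability, and the existence of periodic solutions to second order nonlinear ordinary differential equations, J. Differential Equations 22 (1976) 467--477.

\bibitem{ClTu} A.~Clarke, D.~Turaev, Arnold diffusion in multidimensional convex billiards, Duke Math. J. 172 (2023) 1813--1878.

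\bibitem{DLS} A.~Delshams, R.~de~la~Llave, T.~M.~Seara, Geometric properties of the scattering map of a normally hyperbolic invariant manifold, Adv. Math. 217 (2008) 1096--1153.

\bibitem{Do} R.~Douady, Stabilit\'e ou instabilit\'e des points fixes elliptiques, Ann. Sci. \'Ecole Norm. Sup. (4) 21 (1988) 1--46.

\bibitem{Fa} B.~Fayad, Lyapunov unstable elliptic equilibria, J. Amer. Math. Soc. 36 (2023) 81--106.

\bibitem{FPSS} B.~Fayad, J.~Paradela, M.~Saprykina, T.~M.~Seara, On the density of Lyapunov unstable elliptic equilibria, arXiv:2609.03722.

\bibitem{FeSaZa} G.~Feltrin, J.~C.~Sampedro, F.~Zanolin, Periodic solutions to superlinear indefinite planar systems: a topological degree approach, arXiv preprint, November 2022.

\bibitem{FeZa} G.~Feltrin, F.~Zanolin, Existence of positive solutions in the superlinear case via coincidence degree: the Neumann and the periodic boundary value problems, Adv. Differential Equations 20 (2015) 937--982.

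\bibitem{Ge} V.~Gelfreich, Reference systems for splittings of separatrices, Nonlinearity 10 (1997) 175--193.

\bibitem{GeTu} V.~Gelfreich, D.~Turaev, Arnold diffusion in a priori chaotic symplectic maps, Comm. Math. Phys. 353 (2017) 507--547.

\bibitem{GLS} M.~Gidea, R.~de~la~Llave, T.~M.~Seara, A general mechanism of diffusion in Hamiltonian systems: qualitative results, Comm. Pure Appl. Math. 73 (2020) 150--209.

\bibitem{Gl} J.~Glimm, Formal stability of Hamiltonian systems, Comm. Pure Appl. Math. 17 (1964) 509--526.

\bibitem{HPS} M.~W.~Hirsch, C.~C.~Pugh, M.~Shub, Invariant manifolds, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{KMV} V.~Kaloshin, J.~N.~Mather, E.~Valdinoci, Instability of resonant totally elliptic points of symplectic maps in dimension 4, Ast\'erisque 297 (2004) 79--116.

\bibitem{La} V.~F.~Lazutkin, Splitting of separatrices for the Chirikov standard map, J. Math. Sci. 128 (2005) 2687--2705 (Russian original, 1984).

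\bibitem{Li99} B.~Liu, The stability of the equilibrium of reversible systems, Trans. Amer. Math. Soc. 351 (1999) 515--531.

\bibitem{Li06} B.~Liu, The stability of the equilibrium of planar Hamiltonian and reversible systems, J. Dynam. Differential Equations 18 (2006) 975--990.

\bibitem{Moe} R.~Moeckel, Generic drift on Cantor sets of annuli, in: Celestial mechanics, Contemp. Math. 292, Amer. Math. Soc., 2002, pp.~163--171.

\bibitem{Mo58} J.~Moser, New aspects in the theory of stability of Hamiltonian systems, Comm. Pure Appl. Math. 11 (1958) 81--114.

\bibitem{Mo62} J.~Moser, On invariant curves of area-preserving mappings of an annulus, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1962) 1--20.

\bibitem{Ne} A.~I.~Neishtadt, The separation of motions in systems with rapidly rotating phase, J. Appl. Math. Mech. 48 (1984) 133--139.

\bibitem{SiMo} C.~L.~Siegel, J.~K.~Moser, Lectures on celestial mechanics, Springer, 1971.

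\bibitem{Us} S.~Ushiki, Sur les liaisons-cols des syst\`emes dynamiques analytiques, C. R. Acad. Sci. Paris S\'er. A 291 (1980) 447--449.

\end{thebibliography}

\end{document}
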